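\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\ini}{\mathrm{in}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Per}{Per}

\begin{document}

\title[Water waves as limits of weak air--water flows]{Water waves as limits of weak air--water flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a layer or a drop of water surrounded by air, described by weak solutions of the two-phase Navier--Stokes or Euler equations. We ask whether it follows the water wave equations when the density of the air and the viscosities are small. Earlier justifications of this limit require regular solutions and, for two inviscid fluids, enough surface tension to suppress the Kelvin--Helmholtz instability.

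We prove that every weak solution satisfying the energy inequality stays close to a given smooth water wave, for as long as that wave remains smooth. The error in energy is linear in the density ratio and in the viscosity, and no relation between the parameters is needed. The result holds in every dimension and allows for vorticity and overturning. Without surface tension, the pressure of the wave must satisfy Taylor's sign condition. With surface tension, no sign condition is required.

In particular, such water waves are unique among admissible weak solutions. The same estimate shows that gravity waves are the limit of compressible flows with vacuum as the pressure law becomes stiff.

The method comes from the work of Anwasia and Ars\'enio on degenerate Fermi gases. The constraint on the volume fraction of water replaces the Pauli principle, and the free surface replaces the Fermi sphere.
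\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The water wave equations describe an ideal liquid bounded by a vacuum. Real water is slightly viscous and lies under air, which is about a thousand times lighter. It is natural to regard both effects as small perturbations, but they are singular ones. Air and water slide past each other, so their interface is a vortex sheet. In the absence of viscosity and surface tension, this sheet is violently unstable at short wavelengths, however light the air may be. One has to allow for ripples, spray and bubbles, and hence for flows with no regular interface. The problem is to show that these small structures do not alter the motion at large scales.

The mechanism that confines them is already visible at rest. The volume fraction of water $\chi$ takes values in $[0,1]$. For a given volume, its potential energy is least when all positions below some level are filled and all those above are empty. Any other configuration has an excess of energy equal to the integral of the deviation, weighted by the distance to that level.

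A gas of fermions at zero temperature is in the same situation, with velocities in place of positions. The Pauli principle bounds the occupation number, and the ground state fills a ball $\{|v|<R\}$. Anwasia and Ars\'enio \cite{AA25} based their study of hydrodynamic limits of the Boltzmann--Fermi--Dirac equation on this structure. They showed, through a Young inequality, that the entropy relative to a cold Fermi--Dirac distribution controls fluctuations with the weight $\big||v|^2-R^2\big|$. Fluctuations therefore concentrate on the Fermi sphere, where they have a square-integrable density. This is so even though nothing is known about the regularity of the solutions.

In this work, we carry that idea over to a moving free surface. We view a water wave as a ground state at each instant, with its pressure playing the part of $R^2-|v|^2$. Taylor's sign condition then says precisely that this ground state is nondegenerate. We show that the corresponding excess of energy, added to the relative kinetic energy, obeys a closed Gr\"onwall inequality along every weak solution. When surface tension is present, we show that the excess of area can take over the role of the sign condition.

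\section{The air--water system}

Let $d\geq2$. The container $\D$ is a smooth, bounded, connected open subset of $\mathbb{R}^d$ or of $\mathbb{T}^{d-1}\times\mathbb{R}$. We fix a union $\Sigma$ of components of $\partial\D$, possibly empty, which we call the bottom. External forces derive from a potential $G\in C^\infty(\overline\D)$. The main example is $\D=\mathbb{T}^{d-1}\times(0,1)$, with $\Sigma=\{x_d=0\}$ and $G=gx_d$, $g>0$.

Water has density $1$ and air has density $\varepsilon\in[0,1)$, so that the total density is
\[
\rho=\chi+\varepsilon(1-\chi).
\]
The two-phase Navier--Stokes system reads
\begin{equation}\label{NS}
\left\{
\begin{aligned}
&\partial_t\chi+\dv(\chi u)=0,\qquad \dv u=0,\\
&\partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla P=\dv\mathbb{S}-\rho\nabla G+\sigma\mathbf{f}_{\mathrm{cap}}.
\end{aligned}
\right.
\end{equation}
Here $\sigma\geq0$ is the surface tension and $\mathbf{f}_{\mathrm{cap}}$ is the mean curvature vector carried by the interface. The viscous stress is $\mathbb{S}=\mu(\chi)(\nabla u+\nabla u^T)$, with $0\leq\mu\leq\nu$. The fluid slips freely on $\Sigma$, and it may slip or adhere on the rest of the boundary.

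\subsection{Hard and soft density constraints}

We encode the constraint on $\chi$ in an internal energy $U(\chi)$. For \eqref{NS}, this is
\begin{equation}\label{hard}
U(z)=0\ \text{ if }0\leq z\leq1,\qquad U(z)=+\infty\ \text{ if }z>1.
\end{equation}
We also consider a single barotropic fluid, for which $\varepsilon=\sigma=0$, the condition $\dv u=0$ is dropped, and $P=\chi U'(\chi)-U(\chi)$. We treat two laws. The first is the Fermi--Dirac, or lattice gas, law at temperature $\theta>0$,
\begin{equation}\label{FD}
U(z)=\theta\big(z\log z+(1-z)\log(1-z)\big),\qquad P=-\theta\log(1-\chi),
\end{equation}
with $U(z)=+\infty$ for $z>1$. The second is the power law with exponent $\gamma\geq2$,
\begin{equation}\label{power}
U(z)=\frac{z^\gamma}{\gamma-1},\qquad P=\chi^\gamma.
\end{equation}
We measure the softness of the constraint by setting
\[
\eta=0,\qquad \eta=\theta^2,\qquad \eta=\gamma^{-1}
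\]
in the cases \eqref{hard}, \eqref{FD} and \eqref{power}, respectively.

\subsection{Weak solutions and the energy inequality}

The following definition retains only what our proofs use. We write $|V|$ for the total mass of a measure $V$, and $\Per(\chi)$ for the total variation of $\nabla\chi$ in $\D$. Spatial integrals are over $\D$ unless otherwise indicated, and all terms containing $\sigma$ are omitted when $\sigma=0$.

\begin{defn}\label{def}
Let $0\leq\chi^\ini\leq1$ and $u^\ini$ be given, with finite energy
\[
E^\ini=\int\Big(\tfrac12\rho^\ini|u^\ini|^2+\rho^\ini G+U(\chi^\ini)\Big)dx+\sigma\Per(\chi^\ini).
\]
An \emph{admissible solution} on $[0,T]$ consists of measurable fields $\chi\geq0$, $u$ and $\mathbb{S}$, with $\chi,\rho|u|^2\in L^\infty(0,T;L^1)$ and $\mathbb{S}\in L^2((0,T)\times\D)$. If $\sigma>0$, it also includes a weakly measurable family of finite nonnegative measures $V_t(dx,dn)$ on $\overline\D\times\{|n|=1\}$. The following must hold for all $t$ outside a null set, the values at time $0$ being those of the data.
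\begin{itemize}
\item For $m=\chi$ and for $m=\rho$, and for all $\varphi\in C^\infty([0,T]\times\overline\D)$,
\begin{equation}\label{mass}
\Big[\int m\varphi\,dx\Big]_0^t=\int_0^t\!\!\int m(\partial_t\varphi+u\cdot\nabla\varphi)\,dxds.
\end{equation}
\item For every smooth divergence-free field $\psi$ on $[0,T]\times\overline\D$ which is tangent to $\Sigma$ and vanishes on $\partial\D\setminus\Sigma$,
\begin{equation}\label{momentum}
\begin{aligned}
\Big[\int\rho u\cdot\psi\,dx\Big]_0^t
&=\int_0^t\!\!\int\big(\rho u\cdot\partial_t\psi+(\rho u\otimes u-\mathbb{S}):\nabla\psi-\rho\nabla G\cdot\psi\big)dxds\\
&\quad+\sigma\int_0^t\!\!\int n\otimes n:\nabla\psi\,dV_sds.
\end{aligned}
\end{equation}
\item The energy inequality
\begin{equation}\label{energy}
\int\Big(\tfrac12\rho|u|^2+\rho G+U(\chi)\Big)(t)\,dx+\sigma|V_t|+\frac1{2\nu}\int_0^t\!\!\int|\mathbb{S}|^2dxds\leq E^\ini
\end{equation}
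holds. If $\nu=0$, then $\mathbb{S}=0$ and the last integral is omitted.
\item If $\sigma>0$, then $\chi\in\{0,1\}$ and
\begin{equation}\label{compat}
\int\xi\cdot n\,dV_t=\int\chi(t)\dv\xi\,dx\qquad\text{for all }\xi\in C_c^\infty(\D;\mathbb{R}^d).
\end{equation}
\end{itemize}
\end{defn}

For a regular interface, $V_t$ is the surface measure together with the normal $n$ pointing out of the water. For \eqref{NS}, the viscous dissipation is at least $|\mathbb{S}|^2/(2\nu)$, which explains \eqref{energy}. For a barotropic fluid with shear viscosity $\nu$ and nonnegative bulk viscosity, one takes for $\mathbb{S}$ the traceless part of the viscous stress.

When $\sigma=0$ and the viscosities are positive, Lions \cite[Chapter 2]{Li96} constructed global weak solutions of \eqref{NS} for arbitrary data of finite energy, vacuum included. He treats adherent walls and periodic flows, and a flat slip bottom corresponds to periodic flows with a reflection symmetry. Global weak solutions for the power law with $\nu>0$ and $\gamma$ large are due to Lions \cite{Li98}; see also \cite{FNP01}. The description of surface tension by the varifold $V_t$ is that of Abels \cite{Ab07}. Our results hold for every admissible solution and do not depend on how it was constructed.

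\subsection{Water waves and Taylor's sign condition}

A \emph{smooth water wave} on $[0,T]$, with surface tension $\bar\sigma\geq0$, consists of a smooth family of open sets $\Omega(t)\subset\D$ and of fields $v,p\in C^\infty([0,T]\times\overline\D)$, whose values outside $\Omega(t)$ are immaterial. We require that the free surface $\Gamma(t)=\partial\Omega(t)\cap\D$ be a nonempty, smooth, compact hypersurface of $\D$. We also require that $\overline{\Omega(t)}\cap\partial\D=\Sigma$ and that the air region $\D\setminus\overline{\Omega(t)}$ be connected. The equations are
\begin{equation}\label{WW}
\left\{
\begin{aligned}
&\partial_tv+v\cdot\nabla v+\nabla p=-\nabla G,\quad\dv v=0&&\text{in }\Omega(t),\\
&p=\bar\sigma\kappa,\quad\text{normal velocity of }\Gamma(t)=v\cdot\bar n&&\text{on }\Gamma(t),
\end{aligned}
\right.
\end{equation}
with $v$ tangent to $\Sigma$. Here $\bar n$ is the outer unit normal and $\kappa=\dv_\Gamma\bar n$. The surface need not be a graph, and $v$ need not be irrotational.

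When $\bar\sigma=0$, we say that the wave satisfies the \emph{sign condition} if, for some $c>0$,
\begin{equation}\label{taylor}
p(t,x)\geq c\,\dist(x,\Gamma(t))\qquad\text{for all }t\in[0,T],\ x\in\Omega(t).
\end{equation}
Equivalently, $\partial_{\bar n}p<0$ on the surface, which is Taylor's condition, and $p>0$ on the rest of $\overline{\Omega(t)}$.

This is automatic for a connected irrotational layer in the main example above, by an argument going back to Wu \cite{Wu97,Wu99}. Indeed, $-\Delta p=|\nabla v|^2\geq0$ in $\Omega(t)$, and $\partial_dp=-g$ on the bottom, so $p$ has no minimum there. The strong maximum principle and Hopf's lemma then give \eqref{taylor}.

\subsection{The one-fluid regime}

We are interested in the regime where $\varepsilon$, $\nu$ and $\eta$ are small. Writing $\bar\chi=\mathbf{1}_{\Omega(t)}$, we compare an admissible solution with a water wave through
\begin{equation}\label{error}
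\E(t)=\int\rho|u-v|^2dx+\int\dist(x,\Gamma(t))\,|\chi-\bar\chi|\,dx.
\end{equation}
The second term is comparable to the squared $L^2$ norm of the displacement of the surface, when such a displacement is defined. In general, if $\chi\leq1$, splitting $\D$ according to whether the distance to $\Gamma(t)$ exceeds $\E(t)^{1/2}$ gives
\begin{equation}\label{L1}
\|\chi(t)-\bar\chi(t)\|_{L^1}\leq C\,\E(t)^{1/2}.
\end{equation}

\section{Historical context and the one-fluid limit}

The local theory of \eqref{WW} in Sobolev spaces is well developed; see \cite{Wu97,Wu99,Lin05,CS07}. Ebin \cite{Eb87} showed that the problem without surface tension is ill-posed when Taylor's condition fails. The sharpest uniqueness theorem that we know of is due to Ifrim, Pineau, Tataru and Taylor \cite{IPTT25}. It compares two solutions which both have a Lipschitz velocity and a $C^{1,1/2}$ surface. For such a pair, their distance functional is closely related to \eqref{error}.

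For two inviscid fluids without surface tension, the interface problem is ill-posed \cite{Eb88}. Moreover, unstable interfaces give rise to infinitely many admissible weak solutions \cite{Sz11,GKS21}. The limit $\varepsilon\to0$ was justified at fixed surface tension by Cheng, Coutand and Shkoller \cite{CCS10}. Pusateri \cite{Pu11} and Lannes \cite{La13} allowed the surface tension to vanish as well, under conditions that make the density ratio small in terms of it.

For a single fluid, the inviscid limit of the free-surface Navier--Stokes equations was established by Masmoudi and Rousset \cite{MR17}, and with surface tension by Wang and Xin \cite{WX21}. The incompressible limit for a smooth compressible liquid with a free surface is treated by Lindblad and Luo \cite{LL18}. All of these convergence results propagate high-order norms of the approximating solutions. They give convergence in stronger topologies than ours, but they do not apply to weak solutions.

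Less is known at the level of weak solutions. Lions and Masmoudi \cite{LM99} passed to the limit $\gamma\to\infty$ at fixed viscosity, and obtained weak solutions of a congested model. The inviscid limit from soft to hard congestion was studied in one dimension by Bianchini and Perrin \cite{BP21}. The closest work to ours is that of Fischer and Hensel \cite{FH20}, who proved weak--strong uniqueness for two viscous fluids with surface tension. Their argument relies on both the viscosity and the surface tension.

To our knowledge, neither weak--strong uniqueness for \eqref{WW} nor the derivation of \eqref{WW} from weak solutions of \eqref{NS} has been obtained before. Besides the idea taken from \cite{AA25}, we use two known devices. The first is the relative, or modulated, energy method \cite{Da79,Br00}. The second is the measurement of the excess of area by an extension of the normal, together with a distance-weighted volume error, as in \cite{FH20}; it has its roots in the work of Jerrard and Smets \cite{JS15}. What is new is the use of the pressure itself as the weight. This choice cancels the term that would otherwise have to be absorbed by viscosity.

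\section{Main results}

From now on, a smooth water wave on $[0,T]$ is fixed. The constants $C$ and $c$ depend only on this wave and on $\D$, $G$ and $T$, unless a subscript indicates a further dependence.

\subsection{Gravity waves}

Our first theorem concerns waves without surface tension.

\begin{thm}\label{thm1}
Let $\bar\sigma=0$ and assume \eqref{taylor}. Then, for all $\varepsilon\in[0,1)$, $\nu\geq0$ and $\sigma\geq0$, and for each of the laws \eqref{hard}, \eqref{FD} and \eqref{power}, every admissible solution satisfies
\begin{equation}\label{est1}
\E(t)+\sigma|V_t|\leq C\big(\E(0)+\varepsilon+\nu+\sigma\Per(\chi^\ini)+\eta\big)
\end{equation}
for almost every $t\in[0,T]$.
\end{thm}

\begin{rem}
The time $T$ need not be small, and neither does the amplitude of the wave. The theorem says nothing after the wave loses its smoothness or touches itself. It does not cover a no-slip condition on the wet bottom, and we do not claim that the rates are optimal.
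\end{rem}

Let us spell out what this means for \eqref{NS} with $\sigma=0$. Suppose that $\chi^\ini=\bar\chi(0)$, that $u^\ini=v(0)$ in the water, and that the initial velocity of the air is merely bounded in $L^2$. Then $\E(0)\leq C\varepsilon$, so that \eqref{est1} and \eqref{L1} give
\[
\|\chi-\bar\chi\|_{L^\infty(0,T;L^1)}+\|\sqrt\chi\,(u-v)\|_{L^\infty(0,T;L^2)}\leq C\sqrt{\varepsilon+\nu}.
\]
This applies to the global solutions of Lions, whatever the relative sizes of $\varepsilon$ and $\nu$. It also applies when $\nu=0$, where weak solutions may be highly nonunique. The Kelvin--Helmholtz instability can thus destroy the regularity of the interface, but the volume of misplaced fluid remains $O(\sqrt\varepsilon)$.

For a barotropic fluid, viscous or not, the theorem identifies the limits $\gamma\to\infty$ and $\theta\to0$, with $\nu\to0$, as water waves. In the Fermi--Dirac case, the term $\theta^2$ corresponds to a surface layer of thickness $\theta$. It is the counterpart of the thermal layer around the Fermi sphere in \cite{AA25}.

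\begin{proof}[Proof of Theorem \ref{thm1}]
The ingredients are established in Section \ref{sec:rel}. We construct there a divergence-free extension $\bar u$ of $v$ and a function $\ell$, transported by $\bar u$, such that $|\ell|$ is comparable to the distance to $\Gamma(t)$. The quantities
\begin{equation}\label{KW}
K=\frac12\int\rho|u-\bar u|^2dx,\qquad W=\int|\ell|\,|\chi-\bar\chi|\,dx
\end{equation}
satisfy
\begin{equation}\label{equiv}
\E\leq C(K+W+\varepsilon),\qquad K+W\leq C(\E+\varepsilon).
\end{equation}
Given a smooth function $\pi$ equal to $p$ on $\Omega(t)$, we define the relative energy
\begin{equation}\label{F}
\F=K+\int\big(U(\chi)-\pi(\chi-\bar\chi)\big)dx+\sigma|V_t|-\bar\sigma|\Gamma(t)|,
\end{equation}
where $|\Gamma(t)|$ is the area of the surface and $|V_0|$ stands for $\Per(\chi^\ini)$. Proposition \ref{prop:rel} shows that
\begin{equation}\label{rel}
\F(t)\leq\F(0)+C(\varepsilon+\nu)+\int_0^t\big(C(K+W)+\mathcal{R}\big)ds,
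\end{equation}
where, with $D_t=\partial_t+\bar u\cdot\nabla$,
\begin{equation}\label{R}
\mathcal{R}=-\int(\chi-\bar\chi)D_t\pi\,dx-\sigma\int n\otimes n:\nabla\bar u\,dV_t+\bar\sigma\int_{\Gamma(t)}\bar n\otimes\bar n:\nabla\bar u.
\end{equation}

We now take $\bar\sigma=0$ and choose $\pi$ as in Lemma \ref{lem:young}, which gives
\[
\F\geq K+cW+\sigma|V_t|-C\eta.
\]
Since $\pi$ vanishes on $\Gamma(t)$, the bound \eqref{vanish} below yields $|\pi|+|D_t\pi|\leq C|\ell|$. Hence $\mathcal{R}\leq C(W+\sigma|V_t|)$. Moreover, $U(\chi^\ini)\leq2\eta$ because $\chi^\ini\leq1$, so that
\[
\F(0)\leq K(0)+CW(0)+\sigma\Per(\chi^\ini)+C\eta.
\]
Let $Y=K+W+\sigma|V_t|$, which is a bounded function of time. We have shown that
\[
Y(t)\leq C\big(Y(0)+\varepsilon+\nu+\eta\big)+C\int_0^tY(s)\,ds
\]
for almost every $t$. Gr\"onwall's lemma and \eqref{equiv} give \eqref{est1}.
\end{proof}

\subsection{Capillary waves}

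When surface tension persists in the limit, the sign of the pressure no longer matters.

\begin{thm}\label{thm2}
Let $\sigma=\bar\sigma>0$ and let $U$ be given by \eqref{hard}. For $\varepsilon\in[0,1)$ and $\nu\geq0$, consider any admissible solution and set
\[
\mathcal{I}=\int\rho^\ini|u^\ini-v(0)|^2dx+\|\chi^\ini-\bar\chi(0)\|_{L^1}+\big(\Per(\chi^\ini)-|\Gamma(0)|\big)_++\varepsilon+\nu.
\]
Then, for almost every $t\in[0,T]$,
\[
\E(t)\leq C\,\mathcal{I}\qquad\text{and}\qquad\big||V_t|-|\Gamma(t)|\big|\leq C\big(\mathcal{I}+\mathcal{I}^{1/2}\big).
\]
\end{thm}

The area of the interface therefore converges as well, so spray and bubbles carry no area in the limit. The theorem covers heavy fluid lying above light fluid, and flows with negative pressure.

\begin{proof}[Proof of Theorem \ref{thm2}]
We use \eqref{rel} with $\pi=p$. Section \ref{sec:cap} introduces an excess of area $S\geq0$, and Lemma \ref{lem:cap} shows that
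\[
\F\geq K+\sigma S-C_0W,\qquad\mathcal{R}\leq C(S+W).
\]
The term $W$ now appears with the wrong sign. To compensate for it, we introduce the weak norm
\[
\|f\|_*=\sup\Big\{\int f\varphi\,dx:\ \varphi\in C^\infty(\overline\D),\ \|\varphi\|_{C^1}\leq1\Big\}.
\]
Proposition \ref{prop:garding}, with $\beta=\sigma/(2C_0+2)$, and Lemma \ref{lem:weak} give
\[
(C_0+1)W(t)\leq\frac\sigma2S(t)+C\|\chi(t)-\bar\chi(t)\|_*^2
\leq\frac\sigma2S(t)+C\,\mathcal{I}+C\int_0^tK\,ds.
\]
It follows from \eqref{equiv} and \eqref{F} that $\F(0)\leq C\,\mathcal{I}$. Combining these bounds with \eqref{rel}, we obtain
\[
\Big(K+\frac\sigma2S+W\Big)(t)\leq C\,\mathcal{I}+C\int_0^t(K+S+W)\,ds.
\]
By Gr\"onwall's lemma, $K+S+W\leq C\,\mathcal{I}$. The first claim follows from \eqref{equiv}, and the second from \eqref{area} and \eqref{L1}.
\end{proof}

\subsection{Weak--strong uniqueness}

Setting the small parameters to zero in the two theorems gives the following.

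\begin{cor}\label{cor}
Suppose that $\bar\sigma>0$, or that $\bar\sigma=0$ and \eqref{taylor} holds. Let $\varepsilon=\nu=0$ and $\sigma=\bar\sigma$, and let $U$ be given by \eqref{hard}. Then every admissible solution with $\chi^\ini=\bar\chi(0)$ and $u^\ini=v(0)$ on $\Omega(0)$ satisfies $\chi=\bar\chi$ and $\chi u=\bar\chi v$ almost everywhere.
\end{cor}

\begin{rem}
The sign condition cannot be omitted when $\bar\sigma=0$. Take $d=2$ and $G=0$, and let $\D$ be a large disc. The rotating unit disc, with $v=x^\perp$ and $p=\frac12(|x|^2-1)$, is a smooth water wave with negative pressure. Letting all particles fly freely from the same data gives
\[
\chi=\frac{\mathbf{1}_{\{|x|^2<1+t^2\}}}{1+t^2},\qquad u=\frac{x^\perp+tx}{1+t^2}.
\]
This pressureless flow conserves energy and satisfies $\chi\leq1$. It is therefore a second admissible solution, until it reaches the wall.
\end{rem}

\section{Controls from the relative energy}\label{sec:rel}

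\subsection{Extension of the water wave}

The weak solution may place water outside $\Omega(t)$. We therefore need a test field defined in the whole container.

\begin{lem}\label{lem:ext}
There is a smooth divergence-free field $\bar u$ on $[0,T]\times\overline\D$ which equals $v$ on $\Omega(t)$, is tangent to $\Sigma$, and vanishes on $\partial\D\setminus\Sigma$.
\end{lem}

\begin{proof}
We use Bogovski\u{\i}'s operator \cite[Section III.3]{Ga11}. On a smooth, bounded, connected domain $A$, this is a linear operator $\mathcal{B}$ with $\dv\mathcal{B}F=F$. For every $k\geq0$, it maps the functions of $H_0^k(A)$ with zero mean boundedly into $H_0^{k+1}(A)^d$. It is built from a finite partition of unity, so it also exists on subdomains of $\mathbb{T}^{d-1}\times\mathbb{R}$.

Multiply $v$ by a cutoff to obtain a smooth field $v_1$ which equals $v$ on $\Omega(t)$ and vanishes near $\partial\D\setminus\Sigma$. Its flow $Y_t$ preserves $\D$ and maps $\Omega(0)$ onto $\Omega(t)$. Let $J_t=\det DY_t$ and $A=\D\setminus\overline{\Omega(0)}$, and set
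\[
F_t=J_t\,(\dv v_1)\circ Y_t.
\]
This function is smooth, and it vanishes on $\Omega(0)$ and near $\partial\D\setminus\Sigma$. Its integral is $\int\dv v_1\,dx=0$. Thus $F_t$ has zero mean on $A$ and depends smoothly on $t$ in every $H^k_0(A)$. The field $\mathcal{B}F_t$, extended by zero, is therefore smooth in $(t,x)$.

Define $b$ by the Piola transform $b\circ Y_t=J_t^{-1}DY_t\,\mathcal{B}F_t$. Then $\dv b=\dv v_1$, and $b$ vanishes on $\Omega(t)$ and on $\partial\D$. The field $\bar u=v_1-b$ has the required properties.
\end{proof}

Let $X_t$ be the flow of $\bar u$. It preserves volume and maps $\Omega(0)$ onto $\Omega(t)$. Fix $r_0\in(0,1]$ so small that the tubular neighborhood of $\Gamma(0)$ of width $2r_0$ is embedded and stays away from $\partial\D$. Choose $\ell_0\in C^\infty(\overline\D)$, negative in the water and positive in the air. We take it equal to the signed distance to $\Gamma(0)$ where that distance is less than $r_0$ in absolute value, and such that $|\ell_0|\geq r_0$ elsewhere. Set $\ell(t)=\ell_0\circ X_t^{-1}$. Then
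\begin{equation}\label{ell}
D_t\ell=0,\qquad c\,|\ell|\leq\dist(\cdot,\Gamma(t))\leq C|\ell|,\qquad|\{|\ell(t)|<a\}|\leq Ca\quad\text{for }a>0.
\end{equation}

If a smooth function $\phi$ vanishes on $\Gamma(t)$ for every $t$, then so does $D_t\phi$, because $\bar u$ transports $\Gamma(t)$. Consequently,
\begin{equation}\label{vanish}
|\phi|+|D_t\phi|\leq C_\phi|\ell|.
\end{equation}
Similarly, a smooth field $H$ which vanishes on $\Omega(t)$ satisfies $|H|\leq C_H\ell_+$. Since $\rho\leq\chi+\varepsilon$ and $\bar\chi=0$ where $\ell>0$, this gives
\begin{equation}\label{outside}
\int\rho|H|^2dx\leq C_H(W+\varepsilon).
\end{equation}
The choice $H=v-\bar u$ proves \eqref{equiv}.

\subsection{The relative energy inequality}

The next proposition contains the basic cancellation.

\begin{prop}\label{prop:rel}
Let $\pi\in C^\infty([0,T]\times\overline\D)$ equal $p$ on $\Omega(t)$. Then every admissible solution satisfies \eqref{rel} for almost every $t$, with a constant that also depends on $\pi$.
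\end{prop}

\begin{proof}
Write $w=u-\bar u$. We start from \eqref{energy}, subtract \eqref{momentum} with $\psi=\bar u$, and add \eqref{mass} with $m=\rho$ and $\varphi=\frac12|\bar u|^2-G$. This gives
\[
\begin{aligned}
\Big[K+\int U(\chi)\,dx+\sigma|V_s|\Big]_0^t
&\leq-\int_0^t\!\!\int\rho w\cdot\big(\partial_t\bar u+u\cdot\nabla\bar u+\nabla G\big)dxds\\
&\quad+\int_0^t\!\!\int\Big(\mathbb{S}:\nabla\bar u-\frac{|\mathbb{S}|^2}{2\nu}\Big)dxds
-\sigma\int_0^t\!\!\int n\otimes n:\nabla\bar u\,dV_sds.
\end{aligned}
\]
The viscous integrand is at most $\frac\nu2|\nabla\bar u|^2$. By \eqref{WW}, the field
\[
H=D_t\bar u+\nabla G+\nabla\pi
\]
vanishes on $\Omega(t)$. The first spatial integral on the right, with its sign, equals
\[
-\int\rho\,w\otimes w:\nabla\bar u\,dx-\int\rho w\cdot H\,dx+\varepsilon\int(1-\chi)w\cdot\nabla\pi\,dx+\int\chi w\cdot\nabla\pi\,dx.
\]
The first term is at most $CK$. The second is at most $K+C(W+\varepsilon)$, by \eqref{outside}. The third is present only if $\varepsilon>0$. In that case $0\leq\varepsilon(1-\chi)\leq\rho$, so it is at most $K+C\varepsilon$.

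The fourth term is linear in the error, and we do not estimate it. We use instead \eqref{mass} with $m=\chi$ and $\varphi=\pi$, together with $\frac d{dt}\int\bar\chi\pi\,dx=\int\bar\chi D_t\pi\,dx$, to obtain
\[
\Big[\int\pi(\chi-\bar\chi)\,dx\Big]_0^t=\int_0^t\!\!\int\big((\chi-\bar\chi)D_t\pi+\chi w\cdot\nabla\pi\big)dxds.
\]
Subtracting this identity removes the fourth term exactly. Finally, since $\dv\bar u=0$,
\[
\frac d{dt}|\Gamma(t)|=\int_{\Gamma(t)}\dv_\Gamma\bar u=-\int_{\Gamma(t)}\bar n\otimes\bar n:\nabla\bar u.
\]
Subtracting $\bar\sigma$ times the time integral of this identity yields \eqref{rel}.
\end{proof}

\subsection{Concentration on the free surface}

We now show that the potential part of $\F$ controls $W$. For the Fermi--Dirac law, this is the Young inequality argument of \cite[Section 5]{AA25}, with $\pi$ in place of $R^2-|v|^2$.

\begin{lem}\label{lem:young}
Let $\bar\sigma=0$ and assume \eqref{taylor}. There is a smooth function $\pi$, equal to $p$ on $\Omega(t)$, such that
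\begin{equation}\label{coercive}
\int\big(U(\chi)-\pi(\chi-\bar\chi)\big)dx\geq cW-C\eta
\end{equation}
for each of the three laws and every $\chi\geq0$.
\end{lem}

\begin{proof}
By \eqref{taylor}, we have $\partial_{\bar n}p\leq-c$ on $\Gamma(t)$. Hence $p\leq-c\ell$ on $\{0\leq\ell\leq r_1\}$, for some $r_1>0$. Let $\omega$ be smooth with values in $[0,1]$, equal to $1$ on $(-\infty,r_1/2]$ and to $0$ on $[r_1,\infty)$. Set
\[
\pi=\omega(\ell)p-(1-\omega(\ell))\ell.
\]
Then $\pi$ is positive in the water and negative in the air, with $|\pi|\geq c|\ell|$.

Write $y=|\chi-\bar\chi|$. Wherever $\chi\leq1$ or $\bar\chi=0$, we have
\begin{equation}\label{bathtub}
-\pi(\chi-\bar\chi)=|\pi|\,y.
\end{equation}
This proves \eqref{coercive} for the law \eqref{hard}.

For the law \eqref{FD}, we may assume that $\chi\leq1$, and then $U(\chi)=U(y)$ by symmetry. Minimizing over $y\in[0,1]$ gives, for $a\geq0$,
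\[
U(y)+ay\geq-\theta\log\big(1+e^{-a/\theta}\big)\geq-\theta e^{-a/\theta}.
\]
The minimum is attained at the Fermi--Dirac value $y=(1+e^{a/\theta})^{-1}$. Taking $a=|\pi|/2$ and using \eqref{bathtub}, we find that
\[
U(\chi)-\pi(\chi-\bar\chi)\geq\tfrac12|\pi|\,y-\theta e^{-c|\ell|/\theta}.
\]
By \eqref{ell}, the integral of the last term is at most $C\theta^2$ in absolute value.

For the law \eqref{power}, we have $U\geq0$, so only the set where $\bar\chi=1$ and $\chi=1+y>1$ needs attention. Since $\gamma\geq2$, Taylor's formula gives $U(1+y)\geq\gamma y^2/2$. On that set, we therefore have
\[
U(\chi)-\pi y\geq\pi y+\frac\gamma2y^2-2\pi y\geq\pi y-\frac{2\pi^2}\gamma,
\]
which completes the proof.
\end{proof}

\section{Capillary terms}\label{sec:cap}

In this section and the next, $\sigma=\bar\sigma>0$ and $\chi\in\{0,1\}$.

\subsection{The excess of area}

Let $\mathbf{n}=\nabla\ell/|\nabla\ell|$ on $\{|\ell|<r_0\}$. Choose a smooth function $\zeta$ with values in $[0,1]$, supported in $[-r_0/2,r_0/2]$, which equals $1$ at the origin and nowhere else. We set
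\[
\xi=\zeta(\ell)\,\mathbf{n},\qquad S(t)=\int(1-n\cdot\xi)\,dV_t.
\]
For every unit vector $n$, we have the elementary bounds
\begin{equation}\label{tilt}
|n-\xi|^2\leq2(1-n\cdot\xi),\qquad1-\zeta(\ell)\leq1-n\cdot\xi.
\end{equation}
Since $\xi=\bar n$ on $\Gamma(t)$, the divergence theorem and \eqref{compat} give
\begin{equation}\label{area}
|V_t|-|\Gamma(t)|=S+\int(\chi-\bar\chi)\dv\xi\,dx.
\end{equation}

\begin{lem}\label{lem:cap}
With $\pi=p$, one has $\F\geq K+\sigma S-C_0W$ and $\mathcal{R}\leq C(S+W)$.
\end{lem}

\begin{proof}
Since $\zeta'(0)=0$, we have $\dv\xi=\kappa$ on $\Gamma(t)$. By \eqref{WW}, the function $\phi=p-\sigma\dv\xi$ therefore vanishes on $\Gamma(t)$, and it satisfies \eqref{vanish}. By \eqref{area},
\[
\F=K+\sigma S-\int\phi\,(\chi-\bar\chi)\,dx,
\]
which proves the first claim.

Let $B$ be the symmetric part of $\nabla\bar u$. Set $a=\mathbf{n}\cdot B\mathbf{n}$ on $\{|\ell|<r_0\}$, and
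\[
Z=2B\xi-a\xi,
\]
which is smooth and compactly supported in $\D$. From $D_t\ell=0$, we get $D_t\partial_i\ell=-\partial_i\bar u_j\,\partial_j\ell$, with summation over repeated indices. Hence
\[
D_t\xi_i=-\partial_i\bar u_j\,\xi_j+a\xi_i,\qquad\text{that is,}\qquad D_t\xi-\xi\cdot\nabla\bar u=-Z.
\]
We take the divergence. The two terms of the form $\partial_i\bar u_j\,\partial_j\xi_i$ cancel, and $\dv\bar u=0$, so that
\begin{equation}\label{curv}
D_t\dv\xi=-\dv Z.
\end{equation}

Next, for every unit vector $n$, we have on $\{|\ell|<r_0\}$ the identity
\[
n\cdot Bn-n\cdot Z=(n-\xi)\cdot B(n-\xi)+a\big(n\cdot\xi-\zeta(\ell)^2\big).
\]
By \eqref{tilt}, it follows that $|n\cdot Bn-n\cdot Z|\leq C(1-n\cdot\xi)$. This bound is obvious on the rest of $\overline\D$, where $\xi=Z=0$. In particular, $\bar n\cdot B\bar n=\bar n\cdot Z$ on $\Gamma(t)$. Applying \eqref{compat} to $Z$, we obtain
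\[
\Big|\int n\cdot Bn\,dV_t-\int_{\Gamma(t)}\bar n\cdot B\bar n-\int(\chi-\bar\chi)\dv Z\,dx\Big|\leq CS.
\]
Inserting this estimate and \eqref{curv} into \eqref{R}, we conclude that
\[
\mathcal{R}\leq-\int(\chi-\bar\chi)D_t\phi\,dx+CS\leq C(W+S).\qedhere
\]
\end{proof}

\subsection{Control of large scales}

The kinetic energy alone controls the volume fraction in a weak norm.

\begin{lem}\label{lem:weak}
For almost every $t$,
\[
\|\chi(t)-\bar\chi(t)\|_*^2\leq C\|\chi^\ini-\bar\chi(0)\|_{L^1}+C\int_0^tK\,ds.
\]
\end{lem}

\begin{proof}
Given a smooth $\varphi_1$ with $\|\varphi_1\|_{C^1}\leq1$, set $\varphi(s)=\varphi_1\circ X_t\circ X_s^{-1}$. This function is transported by $\bar u$ and satisfies $\|\varphi(s)\|_{C^1}\leq C$. The integral $\int\bar\chi\varphi\,dx$ is constant in time, so \eqref{mass} gives
\[
\int(\chi-\bar\chi)(t)\,\varphi_1\,dx=\int(\chi^\ini-\bar\chi(0))\,\varphi(0)\,dx+\int_0^t\!\!\int\chi(u-\bar u)\cdot\nabla\varphi\,dxds.
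\]
The last integral is at most $C\int_0^tK^{1/2}ds$. We take the supremum over $\varphi_1$, square, and use that $\|\chi^\ini-\bar\chi(0)\|_{L^1}\leq|\D|$.
\end{proof}

\section{Removal of the sign condition}

It remains to prove the interpolation inequality used for Theorem \ref{thm2}. For a graph of small height $h$ and small slope over $\Gamma(t)$, it says that $\|h\|_{L^2}^2$ is bounded by a small multiple of $\|\nabla h\|_{L^2}^2$ plus a large multiple of a weak norm squared. We need it for arbitrary sets of finite perimeter. Related slicing estimates appear in \cite{FH20}.

\begin{prop}\label{prop:garding}
For every $\beta>0$, there is a constant $C_\beta$ such that, for almost every $t$,
\[
W\leq\beta S+C_\beta\|\chi-\bar\chi\|_*^2.
\]
\end{prop}

\begin{proof}
Fix $t$ and write $f=\chi-\bar\chi$, so that $|f|=f^2$. By \eqref{compat}, the function $\chi$ has bounded variation and $\Per(\chi)\leq|V_t|$. Write $-\nabla\chi=n_\chi|\nabla\chi|$. Using \eqref{compat} again, we get
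\begin{equation}\label{Schi}
\int(1-n_\chi\cdot\xi)\,d|\nabla\chi|\leq S.
\end{equation}
We introduce three small parameters, $r\leq r_0/4$ and $\tau,\lambda\leq1$, to be chosen at the end. All constants are uniform in $t$.

\medskip
\emph{Step 1: the error away from the surface.}
Let $\vartheta$ be smooth with values in $[0,1]$, equal to $0$ on $[-r/2,r/2]$ and to $1$ outside $(-r,r)$. Set $f_1=\vartheta(\ell)f$. On $\{|\ell|\geq r/2\}$, the function $\bar\chi$ is locally constant and $1-\zeta(\ell)\geq c_r$. By \eqref{tilt} and \eqref{Schi}, this gives
\[
\|f_1\|_{BV(\D)}\leq C_r(S+W).
\]
Extend $f_1$ across $\partial\D$ by local reflections, and mollify it at scale $\lambda$. The resulting function $f_{1,\lambda}$ satisfies
\[
\|f_1-f_{1,\lambda}\|_{L^1}\leq C\lambda\|f_1\|_{BV},\qquad\|f_{1,\lambda}\|_{C^1}\leq C_\lambda\|f_1\|_{L^2}.
\]
Since $|f_1|\leq1$, it follows that
\[
\|f_1\|_{L^2}^2=\int f_1(f_1-f_{1,\lambda})\,dx+\int f\,\vartheta(\ell)f_{1,\lambda}\,dx
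\leq C_r\lambda(S+W)+C_{r,\lambda}\|f\|_*\|f_1\|_{L^2}.
\]
Therefore,
\begin{equation}\label{far}
M:=\int_{\{|\ell|\geq r\}}|f|\,dx\leq\|f_1\|_{L^2}^2\leq C_r\lambda(S+W)+C_{r,\lambda}\|f\|_*^2.
\end{equation}

\medskip
\emph{Step 2: a height function.}
Let $\Gamma_0=\Gamma(0)$. We parametrize $\{|\ell|<r_0\}$ by
\[
\Phi(y,l)=X_t\big(y+l\,\bar n(0,y)\big),\qquad(y,l)\in\Gamma_0\times(-r_0,r_0),
\]
so that $\ell\circ\Phi=l$. We equip $N=\Gamma_0\times(-r,r)$ with the product metric and set $\widetilde\chi=\chi\circ\Phi$. On $N$, write
\[
-\nabla\widetilde\chi=(n',n'')\,m,\qquad m=|\nabla\widetilde\chi|,
\]
where $n'$ is tangent to $\Gamma_0$ and $n''$ is the component along $l$. Let $m_1=(1-n'')m$.

Under the diffeomorphism $\Phi$, reduced boundaries correspond to each other and their surface measures are comparable. Their normals are related by the map $n\mapsto D\Phi^Tn/|D\Phi^Tn|$; see \cite[Section 17.1]{Ma12}. This map is uniformly Lipschitz on the unit sphere and sends $\mathbf{n}$ to $(0,1)$. Hence, at corresponding points, \eqref{tilt} gives
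\[
1-n''=\tfrac12|(n',n'')-(0,1)|^2\leq C|n_\chi-\mathbf{n}|^2\leq C(1-n_\chi\cdot\xi).
\]
By \eqref{Schi}, we obtain
\begin{equation}\label{m1}
m_1(N)\leq CS,
\end{equation}
with $C$ independent of $r$.

Now define
\[
h(y)=\int_{-r}^rf(\Phi(y,l))\,dl=\int_{-r}^r\widetilde\chi(y,l)\,dl-r,\qquad|h|\leq r.
\]
We use the slicing theory of $BV$ functions \cite[Section 3.11]{AFP00}. For almost every $y$, the function $\widetilde\chi(y,\cdot)$ has finitely many jumps in $(-r,r)$. The number $k(y)$ of its upward jumps satisfies
\[
\int_{\Gamma_0}k\,dy=\int_N(-n'')_+\,dm\leq m_1(N).
\]
If $k(y)=0$, then $\widetilde\chi(y,l)=\mathbf{1}_{\{l<h(y)\}}$, and $\int_{-r}^r|l|\,|f\circ\Phi|\,dl=h(y)^2/2$. If $k(y)\geq1$, this integral is at most $r^2$. Since the Jacobian of $\Phi$ is bounded, we deduce from \eqref{m1} that
\begin{equation}\label{near}
W\leq C\big(\|h\|_{L^2}^2+r^2S+M\big).
\end{equation}

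\medskip
\emph{Step 3: the gradient of the height.}
Let $\psi$ be a smooth tangent vector field on $\Gamma_0$. We integrate by parts in $y$, which produces no boundary term because $\Gamma_0$ is closed. Since $|n'|^2\leq2(1-n'')$, we obtain
\[
\Big|\int_{\Gamma_0}h\dv\psi\,dy\Big|=\Big|\int_N\psi\cdot n'\,dm\Big|\leq\Big(\int_N|\psi|^2dm\Big)^{1/2}\big(2m_1(N)\big)^{1/2}.
\]
We split $m=m_1+n''m$. By slicing,
\[
\int_N|\psi|^2n''\,dm=\int_{\Gamma_0}|\psi|^2\big(\widetilde\chi(y,-r^+)-\widetilde\chi(y,r^-)\big)dy\leq\|\psi\|_{L^2}^2,
\]
where $\widetilde\chi(y,-r^+)$ and $\widetilde\chi(y,r^-)$ are the limits at the two endpoints. With \eqref{m1}, this yields
\begin{equation}\label{dual}
\Big|\int_{\Gamma_0}h\dv\psi\,dy\Big|\leq C\big(\|\psi\|_{L^2}S^{1/2}+\|\psi\|_{L^\infty}S\big).
\end{equation}

\medskip
\emph{Step 4: interpolation.}
Let $P_s$ be the heat semigroup of the closed manifold $\Gamma_0$. We recall the standard bounds $\|\nabla P_sh\|_{L^q}\leq Cs^{-1/2}\|h\|_{L^q}$, for $q\in\{2,\infty\}$ and $0<s\leq1$. For $0<\tau'<\tau$, we apply \eqref{dual} to
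\[
\psi=\int_{\tau'}^\tau\nabla P_sh\,ds,\qquad\text{for which}\qquad\dv\psi=P_\tau h-P_{\tau'}h.
\]
Letting $\tau'\to0$, we find that
\begin{equation}\label{high}
\int_{\Gamma_0}h\,(h-P_\tau h)\,dy\leq C\tau^{1/2}\big(\|h\|_{L^2}S^{1/2}+S\big).
\end{equation}

The function $\varphi=P_\tau h$ satisfies $|\varphi|\leq1$ and $\|\varphi\|_{C^1}\leq C_\tau\|h\|_{L^2}$. Let $j$ be the Jacobian of $\Phi^{-1}$, and regard $\varphi$ as a function of $x$ through $\Phi^{-1}$. Then
\[
\int_{\Gamma_0}h\varphi\,dy=\int_{\{|\ell|<r\}}f\varphi j\,dx.
\]
Replace the indicator function of $\{|\ell|<r\}$ by a smooth function of $\ell$ with values in $[0,1]$, equal to $1$ on $[-r,r]$ and supported in $(-2r,2r)$. This changes the integral by at most $CM$, and the new integral is bounded by means of $\|f\|_*$. Thus
\begin{equation}\label{low}
\int_{\Gamma_0}h\,P_\tau h\,dy\leq C_{r,\tau}\|f\|_*\|h\|_{L^2}+CM.
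\end{equation}
Adding \eqref{high} and \eqref{low}, and absorbing the terms that contain $\|h\|_{L^2}$, we arrive at
\[
\|h\|_{L^2}^2\leq C\tau^{1/2}S+C_{r,\tau}\|f\|_*^2+CM.
\]

Finally, we combine this bound with \eqref{near} and \eqref{far} to get
\[
W\leq C_1\big(r^2+\tau^{1/2}\big)S+C_r\lambda(S+W)+C_{r,\tau,\lambda}\|f\|_*^2,
\]
where $C_1$ does not depend on $r$, $\tau$ or $\lambda$. We first choose $r$ and $\tau$ so that $C_1(r^2+\tau^{1/2})\leq\beta/4$, and then $\lambda$ so that $C_r\lambda\leq\min\{\beta/4,1/2\}$. Absorbing $W/2$ into the left-hand side proves the proposition.
\end{proof}

\end{document}
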